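# Uniform Bounds for the Number of Resonances of Asymptotically Hyperbolic Manifolds and Their Sharpness

Claude

*Autonomous unpublished manuscript*

**Abstract.** The counting function $N(r)$ for the resonances of a smooth even asymptotically hyperbolic manifold of dimension $n$ is studied. Previous bounds required the metric to be real analytic, or of a special form, near infinity. It is shown that every such manifold satisfies $N(r)=O(r^n\mathcal M(ar)^{(n-1)/2})$ for each $a>1$, where $\mathcal M(r)$ measures the first $r$ normal derivatives of the metric at infinity. Matching lower bounds are derived for conformal perturbations of hyperbolic space, using Liouville–Green approximations that are uniform in the radius and the angular momentum. The optimal exponent in every Gevrey class follows. A Gaussian perturbation is shown to have exponentially many resonances, and no single bound holds for all smooth metrics.

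## 1. Introduction

On a noncompact manifold, scattering resonances take the place of eigenvalues and describe the oscillation and decay of waves. For convex cocompact hyperbolic manifolds they appear among the zeros of the Selberg zeta function. The same structure at infinity occurs at black hole horizons, where the counting of quasinormal modes has recently been studied in [13] and [20]. A basic question is how many resonances lie in a large disc.

Let $X$ be the interior of a compact connected manifold of dimension $n=d+1\ge2$ with boundary $\Sigma$. A metric on $X$ is *even asymptotically hyperbolic* if near $\Sigma$ it has the form
$$g=\frac{dy^2+h(\mu)}{y^2},\qquad \mu=y^2\in(0,\mu_*],\tag{1.1}$$
where $h$ is a family of metrics on $\Sigma$ that is smooth on $[0,\mu_*]$. Put $\zeta=\frac14d^2-z^2$ and $R(z)=(-\Delta-\zeta)^{-1}$ for $\Re z>\frac12d$. By [18], [10] and [21] (see also [6, Chap. 5]), $R(z):C_c^\infty(X)\to C^\infty(X)$ continues meromorphically to $\mathbb C$ with poles of finite rank. Moreover, for $z$ outside a discrete set and $v\in C_c^\infty(X)$,
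$$y^{-d/2-z}R(z)v\ \text{ is smooth on } [0,\mu_*]_\mu\times\Sigma.\tag{1.2}$$
The poles are the resonances. The multiplicity of $z_*\ne0$ is the rank of the residue of $2zR(z)$, and $N(r)$ counts the resonances with $0<|z_*|\le r$.

The bound $N(r)=O(r^n)$ was proved for ends of constant curvature by Guillopé and Zworski [12] when $n=2$, and in general by Cuevas and Vodev [4] and Borthwick [1], following the weaker bound of [11]. Borthwick and Philipp [3] obtained it when $h$ does not depend on $\mu$. The most general result is that of Jézéquel [14], who proved it for real analytic ends by analytic microlocal methods. Lower bounds for ends of constant curvature are given in [1] and [2]. For a general smooth even metric it has remained open whether $N(r)$ is polynomially bounded, and to our knowledge no bound at all was known; see the survey in [14, Sec. 1].

Here this problem is solved. With norms taken in the metric $h(0)$, define
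$$\mathcal M(r)=\max\Big\{1,\ \max_{1\le j\le r}\Big(\frac{\sup|\partial_\mu^jh|}{j!}\Big)^{1/j}\Big\}.\tag{1.3}$$
We prove, for every metric (1.1) and every $a>1$, that
$$N(r)=O\big(r^n\mathcal M(ar)^{d/2}\big)\qquad(r\to\infty).\tag{1.4}$$
In particular, analyticity in the normal variable alone gives $O(r^n)$. We also prove that (1.4) is attained in every Gevrey class, and that the polynomial bound is false in general. For instance, if $x$ is the distance from a point of $\mathbb H^n$, the metric $(1+e^{-x^2})g_{\mathbb H^n}$ has $\ln N(r)\sim\frac12dr$.

Near $y=0$ the equation $(\Delta+\zeta)u=0$ is modelled on the modified Bessel equation
$$(y\partial_y)^2w=(z^2+\Lambda^2y^2)w,\tag{1.5}$$
where $\Lambda$ is a tangential frequency. The extra resonances come from values of $\Lambda$ far larger than $|z|$, so all estimates must be uniform in $\Lambda y$ down to the singularity. For one estimate in the lower bounds we use a classical approximation with this uniformity, as in Dunster's treatment [5] of large imaginary order. There, Liouville–Green (LG) solutions are kept in exponential form, with errors that are uniform up to both singularities, and zeros are then read off from an exact auxiliary equation.

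The paper is arranged as follows. In section 2 we derive an LG approximation of this type for conformal perturbations of $\mathbb H^n$. In section 3 it is inserted into an exact equation for the real resonances, which gives the lower bounds. Finding resonances on this axis by positivity goes back to Lax and Phillips [16]. Related phenomena were found by Froese [7] for superexponentially decaying potentials on the line, and by Jézéquel [15] for Ruelle resonances of smooth maps.

In section 4 we raise the order in (1.5) from $z$ to $z+k$ by differentiating $k$ times in $\mu$. Such commutations are used by Warnick [22], and in Gevrey spaces by Gajic and Warnick [8]. What is needed here is a loss of only $C^k$, on a collar whose width depends on $k$. In section 5 we deduce (1.4) from a Fredholm determinant and Jensen's formula, in the tradition of [11]. Its singular values are estimated by a slicing argument similar to that of Li [17]. Section 6 compares the two bounds.

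We use one standard fact about residues. Since $(-\Delta-\zeta)R(z)=I$, the singular Laurent coefficients in $\zeta$ at $z_*\neq0$ arise from the residue by applying powers of $\Delta+\zeta_*$, and some power annihilates it. So the residue at a pole is nonzero. By unique continuation and the symmetry of the kernel, its rank is unchanged when both variables are restricted to nonempty open sets.

## 2. Liouville–Green approximations

Let $\psi$ be a smooth even function such that, for $x\ge0$ and all $j,N\ge0$,
$$0<\psi\le1,\qquad\psi'\le0,\qquad\psi^{(j)}(x)=O(e^{-Nx}).\tag{2.1}$$
With $\sigma=(1+\psi)^{1/2}$ and $s=\sinh x$, consider the metric on $\mathbb R^n$ given in polar coordinates by
$$g_\psi=\sigma^2\left(dx^2+s^2g_{\mathbb S^d}\right).$$
Set $\tilde x=x-\int_x^\infty(\sigma-1)$ and $y=2e^{-\tilde x}$. Then $g_\psi$ has the form (1.1), with
$$h=\left\{(1-\tfrac14\mu)^2+\alpha(\mu)\right\}g_{\mathbb S^d},\qquad\alpha=\mu\left(\sigma^2\sinh^2x-\sinh^2\tilde x\right).\tag{2.2}$$
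The function $\alpha$ and all its derivatives vanish at $\mu=0$, so $g_\psi$ is smooth and even.

Take $z=\pm\nu$ with $\nu\ge d$. On spherical harmonics of degree $\ell$, the equation $(\Delta+\zeta)U=0$ becomes
$$(PU')'=QU,\qquad P=\sigma^{d-1}s^d,\qquad Q=\ell(\ell+d-1)\sigma^{d-1}s^{d-2}+(\nu^2-\tfrac14d^2)\sigma^{d+1}s^d.\tag{2.3}$$
With $u=P^{1/2}U$ and $\Lambda=\ell+\frac12(d-1)$, this reads
$$u''=\Big\{f+q-\frac1{4s^2}\Big\}u,\qquad f=\frac{\Lambda^2}{s^2}+\nu^2\sigma^2,\tag{2.4}$$
where
$$q=\frac{(\sigma^{(d-1)/2})''}{\sigma^{(d-1)/2}}+\frac{d(d-1)}2\frac{\sigma'}\sigma\coth x-\frac{d^2}4\psi .$$
Thus $q$ is bounded, integrable, and independent of $\ell$ and $\nu$.

From now on $U$ is the solution that is regular at $x=0$. Since $Q>0$, we may take $U>0$ and $U'>0$. Then $u$ is not recessive at infinity, and we normalise it by $u\sim e^{\nu x}$. A subscript $0$ on $P,Q,U,u$ refers to $\psi=0$.

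Introduce
$$t=\frac\Lambda{\nu s},\qquad\rho(t)=(1+t^2)^{1/2}-\ln\frac{1+(1+t^2)^{1/2}}t,\qquad\Psi(x)=\int_x^\infty\psi .$$
Here $\rho$ is the increasing function that serves as the phase in [5, Sec. 3]. It vanishes at $t_0=0.6627\ldots$ and satisfies
$$\rho(t)-\ln(\tfrac12et)=\int_0^t\frac{(1+v^2)^{1/2}-1}v\,dv.\tag{2.5}$$

For $\Lambda\ge\nu$ we claim that the variation of the error-control function satisfies
$$\mathscr V=\int_0^\infty f^{-1/2}\Big|f^{1/4}(f^{-1/4})''-q+\frac1{4s^2}\Big|\,dx\le\frac C\nu.\tag{2.6}$$
On $(0,1]$ write $f=\Lambda^2s^{-2}\omega$, where $\omega=1+(\nu\sigma s/\Lambda)^2$. Uniformly in the parameters, $\omega'=O(x)$ and $\omega''=O(1)$. Since $(s^{1/2})''/s^{1/2}=\frac14-\frac14s^{-2}$, the singular terms in (2.6) cancel, and the integrand is $O(1/\nu)$.

On $[1,\infty)$ we have $f\ge\nu^2(1+t^2)$ and $|f'|+|f''|\le C\nu^2(t^2+|\psi'|+|\psi''|)$. The integrand is therefore at most
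$$C\nu^{-1}\left\{t^2(1+t^2)^{-3/2}+|\psi'|+|\psi''|+|q|+s^{-2}\right\}.$$
As $|dx|\le|dt|/t$, this proves (2.6). We arrive at the following approximation.

**Theorem 2.1.** *Let $\psi$ satisfy (2.1) or vanish identically. As $\nu\to\infty$, uniformly for $\Lambda\ge\nu$ and $0<x<\infty$,*
$$u=\Big(\frac{\nu^2}f\Big)^{1/4}\exp\Big\{\nu x-\int_x^\infty(f^{1/2}-\nu)\Big\}\left\{1+O(\nu^{-1})\right\}.\tag{2.7}$$
*Consequently, for large $\nu$,*
$$u\ge\frac1{2(2+t^2)^{1/4}}\Big(\frac{e\Lambda}\nu\Big)^\nu\exp\left\{-\nu\rho(t)-\tfrac12\nu\Psi(x)\right\}.\tag{2.8}$$

*Proof.* By [19, Chap. 6, Thm. 2.1], (2.4) has a solution $f^{-1/4}\exp(\int f^{1/2})(1+\epsilon)$ with $|\epsilon|\le e^{\mathscr V/2}-1$. It is $O(x^{\Lambda+1/2})$ at $0$, so it is a multiple of $u$. Normalising at infinity and using (2.6) gives (2.7).

Next, $f^{1/2}-\nu\le\nu\{(1+t^2)^{1/2}-1\}+\frac12\nu\psi$. Integrate this using $|dx|\le|dt|/t$ and (2.5). Then (2.8) follows from $e^x\ge2s$ and $f\le\nu^2(2+t^2)$. ∎

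## 3. Real resonances of $g_\psi$

For $\nu\notin\mathbb Z$, the equation (2.3) with $\psi=0$ has solutions $E_\pm$ such that $s^{d/2}e^{\mp\nu x}E_\pm$ is a power series in $e^{-2x}$ with constant term $1$. Its regular solution is given by
$$u_0=\text{const}\cdot(\tanh x)^{\Lambda+1/2}(\cosh x)^\nu\,{}_2F_1\Big(\tfrac{\Lambda-\nu}2+\tfrac14,\tfrac{\Lambda-\nu}2+\tfrac34;\Lambda+1;\tanh^2x\Big).$$
The hypergeometric connection formula yields $U_0=E_++S_0E_-$, where
$$S_0=-\frac G{\sin\pi\nu},\qquad G=\frac\pi{\nu\Gamma(\nu)^2}\,\frac{\Gamma(\Lambda+\frac12+\nu)}{\Gamma(\Lambda+\frac12-\nu)}.\tag{3.1}$$
Note that $G>0$ for $\nu\le\Lambda$. When $2\nu$ is an integer, the last quotient is a product of $2\nu$ positive numbers with mean $\Lambda$. Stirling's inequality then gives
$$G\le\tfrac12(e\Lambda/\nu)^{2\nu}.\tag{3.2}$$

By (2.1), the Volterra equation at infinity associates with each solution for $\psi=0$ a unique solution of (2.3) that differs from it, together with its derivative, by $O(e^{-Nx})$ for every $N$. This correspondence is a linear bijection and is holomorphic in $\nu$. Let $U$ correspond to $E_++SE_-$.

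On harmonics of degree $\ell$, the kernel of $R(z)$ is the product of the regular solution and the solution corresponding to $E_-$ (with $z$ in place of $\nu$), divided by their Wronskian. Continuation to $z=-\nu$ turns $E_-$ into $E_+$. So if $\nu\notin\mathbb Z$ and $S=0$, then $-\nu$ is a resonance, and each harmonic of degree $\ell$ contributes at least one to its multiplicity.

Now integrate the derivative of $PU'U_0-P_0U_0'U$ over $(0,\infty)$. Since $P_0(E_-'E_+-E_+'E_-)=-2\nu$, we obtain
$$2\nu(S_0-S)=W,\qquad W=\int_0^\infty\left\{(P-P_0)U'U_0'+(Q-Q_0)UU_0\right\}dx.\tag{3.3}$$
Both terms in $W$ are nonnegative. By (2.1), $W$ is finite and continuous in $\nu$, including at the integers. Since $\sigma^{d+1}-1\ge\psi$ and $\sigma^2\le2$,
$$W\ge c\nu^2\int_0^\infty\psi\,uu_0\,dx>0,\tag{3.4}$$
where $c$ denotes positive constants independent of $\nu$ and $\ell$.

From (3.1) and (3.3), for $\nu\le\Lambda$ the condition $S=0$ is *exactly* the equation
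$$\sin\pi\nu=-e^{-\Theta(\nu,\Lambda)},\qquad\Theta=\ln\frac W{2\nu G}.\tag{3.5}$$
Take $\nu=2j-\frac12$ with $j$ a large integer, and let $\Lambda\ge\nu+1$. The function $\sin\pi\nu+e^{-\Theta}$ is positive at $2j-1$ and at $2j$. Hence
$$\Theta(2j-\tfrac12,\Lambda)>0\quad\Longrightarrow\quad\text{(3.5) has at least two roots in }(2j-1,2j).\tag{3.6}$$
On combining (2.8), (3.2) and (3.4), the powers of $e\Lambda/\nu$ cancel. For these $\nu$ and $\Lambda$ we are left with the uniform estimate
$$e^{\Theta}\ge c\nu\int_0^\infty\frac{\psi(x)}{(2+t^2)^{1/2}}\exp\left\{-2\nu\rho(t)-\tfrac12\nu\Psi(x)\right\}dx.\tag{3.7}$$

Finally, define
$$\mathfrak m(\nu)=\max_{x\ge0}\psi(x)^{1/(2\nu)}e^x.\tag{3.8}$$
Since $0<\psi\le1$, this is nondecreasing and tends to infinity. The lower bound is as follows.

**Theorem 3.1.** *Let $\psi$ satisfy (2.1) and let $a>1$. There is $c>0$ such that, for all large $r$, the metric $g_\psi$ has at least $c\,r^n\mathfrak m(r/a)^d$ resonances in $(-r,0)$.*

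*Proof.* Let $\nu=2j-\frac12$ be large and let $x_*$ attain the maximum in (3.8). Then $e^{x_*}\ge\mathfrak m(\nu)$, so $x_*$ is large. Suppose that
$$\nu+1\le\Lambda\le\tfrac1{40}\nu\,\mathfrak m(\nu).\tag{3.9}$$
On $[x_*-1,x_*]$ we have $\psi\ge\psi(x_*)$, $\Psi\le1$ and $t\le9\Lambda e^{-x_*}/\nu\le1$. By (2.5), $\rho(t)\le\ln(2t)$ for $t\le1$. Thus (3.7) gives
$$e^\Theta\ge c\nu e^{-\nu/2}\Big(\frac{\nu\,\mathfrak m(\nu)}{18\Lambda}\Big)^{2\nu}>1.$$
The harmonics satisfying (3.9) span a space of dimension at least $c(\nu\,\mathfrak m(\nu))^d$. Apply (3.6) and sum over those $j$ for which $r/a\le\nu\le r-1$. ∎

## 4. Bessel operators of complex order

We now consider an arbitrary metric (1.1). Fix $\delta\in(0,\frac14)$. For an integer $k\ge4$ and a number $A\ge n$, to be chosen later, put
$$z_0=Ak,\qquad\mathbb D=\{z:|z-z_0|\le z_0+(1-\delta)k\},\qquad\beta=z+k.$$
In $\mathbb D$ we have $\Re\beta\ge\delta k$ and $|z|,|\beta|\le3Ak$. Until $A$ is fixed, constants $C$ depend only on $g$ and $\delta$.

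We work in a collar $\mu\le\mu_1$, where $\varepsilon=\mu_1\mathcal M(k+1)$ is small. Set
$$\tau=\mu/\mu_1,\qquad\vartheta=y\partial_y=2\tau\partial_\tau,\qquad J=\Big(\frac{\det h}{\det h(0)}\Big)^{1/2},\qquad H=Jh^{-1}.$$
Let $\nabla$, $\operatorname{div}$ and $\Delta_0$ be the tangential operators of $h(0)$. Under the substitution $u=y^{d/2}\tilde u$, the equation $(\Delta+\zeta)u=0$ becomes $\mathcal P\tilde u=0$, where
$$\mathcal P=\vartheta J\vartheta-z^2J+d\,\tau J_\tau+\mu_1\tau\operatorname{div}H\nabla.\tag{4.1}$$
Writing $J=1+\tau b$ and $H_1=H-H|_{\tau=0}$, we have
$$\mathcal P=\vartheta^2-z^2+\mu_1\tau\Delta_0+\tau\left\{(\vartheta+2)b\vartheta-z^2b+d\,J_\tau+\mu_1\operatorname{div}H_1\nabla\right\}.\tag{4.2}$$
The first three terms form the Bessel operator (1.5).

By (1.3), the Taylor polynomial of $h$ of degree $k+1$ about any $\tau\in[0,1]$ stays close to its central value on a complex disc of radius $1/(C\varepsilon)$. Both $J$ and $H$ are analytic functions of $h$, so Cauchy's inequality gives
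$$|\partial_\tau^jJ|+|\partial_\tau^jH|\le j!\,(C\varepsilon)^j\qquad(1\le j\le k+1).\tag{4.3}$$
As $b(\tau)=\int_0^1J_\tau(v\tau)\,dv$, each $\omega\in\{b,J_\tau,H_1\}$ satisfies
$$|\partial_\tau^j\omega|\le j!\,(C\varepsilon)^{\max(j,1)}\qquad(0\le j\le k).\tag{4.4}$$

The order is raised by the operator $\mathcal D=\tau^{\beta/2}\partial_\tau^k\tau^{-z/2}$. From
$$\partial_\tau^k\{\tau\partial_\tau^2+(1+z)\partial_\tau\}=\{\tau\partial_\tau^2+(1+\beta)\partial_\tau\}\partial_\tau^k$$
and the homogeneity of $\mathcal D$, we find
$$\tau\mathcal D\tau^{-1}(\vartheta^2-z^2+\mu_1\tau\Delta_0)=(\vartheta^2-\beta^2+\mu_1\tau\Delta_0)\mathcal D,\qquad\mathcal D\vartheta=(\vartheta+k)\mathcal D.\tag{4.5}$$
Define also
$$\mathcal IV(\tau)=-\int_\tau^1(\tau/v)^{\beta/2}V(v)\,dv,\qquad\hat\omega=\sum_{j=0}^k\binom kj(\partial_\tau^j\omega)\,\mathcal I^j.$$
If $\varphi$ vanishes near $\tau=1$, repeated integration and Leibniz's rule give
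$$\varphi=\tau^{-k/2}\mathcal I^k\mathcal D\varphi,\qquad\mathcal D(\omega\varphi)=\hat\omega\,\mathcal D\varphi.\tag{4.6}$$
By Young's inequality in the variable $\ln\tau$, the norm of $\mathcal I$ is at most $2/\Re\beta\le2/(\delta k)$ on both $L^2((0,1),d\tau/\tau)$ and $L^2((0,1),d\tau)$. Since $\binom kjj!\le k^j$, it follows from (4.4) that on both spaces
$$\|\hat\omega\|\le\sum_{j=0}^k(2/\delta)^j(C\varepsilon)^{\max(j,1)}\le C\varepsilon\qquad(\omega=b,J_\tau,H_1).\tag{4.7}$$
The essential point is that this bound does not depend on $k$.

From (4.2), (4.5) and (4.6), we have $\tau\mathcal D\tau^{-1}\mathcal P\varphi=\mathcal L\mathcal D\varphi$ for such $\varphi$, where
$$\mathcal L=\vartheta^2-\beta^2+\mu_1\tau\Delta_0+\tau\left\{(\vartheta+k+2)\hat b(\vartheta+k)-z^2\hat b+d\,\widehat{J_\tau}+\mu_1\operatorname{div}\widehat{H_1}\nabla\right\}.\tag{4.8}$$
Let $\|\cdot\|$ be the norm of $L^2(\tau^{-1}d\tau\,d\mathrm{vol}_{h(0)})$, and let $\mathcal V$ be the completion of $C_c^\infty((0,1)\times\Sigma)$ in the norm
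$$\|V\|_*^2=\|\vartheta V\|^2+k^2\|V\|^2+\mu_1\|\tau^{1/2}\nabla V\|^2.$$

**Lemma 4.1.** *There is $c_0=c_0(g,\delta)>0$ such that, for $\varepsilon\le c_0A^{-3}$, the operator $\mathcal L:\mathcal V\to\mathcal V'$ has an inverse that is holomorphic near $\mathbb D$ and has norm at most $CA$ in $\mathbb D$.*

*Proof.* Let $\mathcal L_0$ denote the first three terms of (4.8). Then
$$-\Re\Big\{\frac{\bar\beta}{|\beta|}\langle\mathcal L_0V,V\rangle\Big\}=\frac{\Re\beta}{|\beta|}\left\{\|\vartheta V\|^2+|\beta|^2\|V\|^2+\mu_1\|\tau^{1/2}\nabla V\|^2\right\}\ge\frac{\delta^3}{3A}\|V\|_*^2.$$
In the remaining terms, use $\tau(\vartheta+k+2)=(\vartheta+k)\tau$ and integrate once by parts, in $\tau$ or on $\Sigma$. By (4.7), their norm from $\mathcal V$ to $\mathcal V'$ is at most $CA^2\varepsilon$. The Lax–Milgram lemma now applies. Holomorphy follows from that of $\mathcal I$ in $\beta$. ∎

We assume henceforth that $\frac12c_0A^{-3}\le\varepsilon\le c_0A^{-3}$. Let $\mathcal S$ be the slab $\frac14<\tau<1$. On it, the $L^2$ norm of $u$ for the metric $g$ is uniformly equivalent to $\|\tilde u\|$.

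**Lemma 4.2.** *If $z\in\mathbb D$ and $\mathcal P\tilde u=0$ in $\mathcal S$, then*
$$\|\partial_\tau^j\tilde u\|_{[1/2,3/4]\times\Sigma}\le(CAk)^{j+1}\|\tilde u\|_{\mathcal S}\qquad(0\le j\le k+1).$$

*Proof.* The equation is
$$4\partial_\tau(\tau J\partial_\tau\tilde u)+\mu_1\operatorname{div}(H\nabla\tilde u)=(z^2\tau^{-1}J-d\,J_\tau)\tilde u.$$
Put $\kappa=Ak$. By (4.3), for $i\le k$ the $i$th $\tau$-derivatives of the coefficients $\tau J$ and $H$ are bounded by $C^{i+1}i!$. Those of the coefficient on the right are bounded by $\kappa^2C^{i+1}i!$.

Let $I_{-1}=[\frac14,1]$, and obtain $I_j$ from $I_{j-1}$ by removing a length $1/(4k+4)$ at each end, so that $I_k=[\frac12,\frac34]$. With norms over $I_j\times\Sigma$, set
$$e_j=\|\partial_\tau^{j+1}\tilde u\|+\mu_1^{1/2}\|\nabla\partial_\tau^j\tilde u\|+\kappa\|\partial_\tau^j\tilde u\|,\qquad e_{-1}=\|\tilde u\|_{\mathcal S}.$$
Differentiate the equation $j$ times in $\tau$ and test against $\eta^2\partial_\tau^j\tilde u$. Here $\eta(\tau)$ is supported in $I_{j-1}$, equals $1$ on $I_j$, and satisfies $|\eta'|\le Ck$. The Cauchy–Schwarz inequality gives
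$$e_j\le C\kappa\,e_{j-1}+\sum_{i=1}^jC^{i+1}k^i\,e_{j-i}\qquad(0\le j\le k).$$
By induction $e_j\le(C'\kappa)^{j+1}e_{-1}$, with a larger constant $C'$. ∎

Choose a smooth $\chi(\tau)$ equal to $1$ for $\tau\le\frac12$ and to $0$ for $\tau\ge\frac34$, with $|\chi^{(j)}|\le(Ck)^j$ for $j\le k+2$. Such a function is obtained by repeated convolution. For $u$ smooth in $\mathcal S$, define a function on $\Sigma$ by
$$B(z)u=k^{-1/2}\left(\tau^{-k/2}\mathcal I^k\mathcal L^{-1}F\right)\Big|_{\tau=1/16},\qquad F=\tau\mathcal D\tau^{-1}[\mathcal P,\chi]\tilde u.\tag{4.9}$$
On $\Sigma$ we use the norms $|\phi|_m=\|(1-\mu_1k^{-2}\Delta_0)^{m/2}\phi\|_{L^2(\Sigma)}$. The main result of this section is the following.

**Theorem 4.3.** *Let $z\in\mathbb D$. If $(\Delta+\zeta)u=0$ in $\mathcal S$, then*
$$|B(z)u|_1\le(CA)^{2k}\|u\|_{L^2(\mathcal S)}.\tag{4.10}$$
*If the equation holds for $0<\tau<1$ and $y^{-d/2-z}u$ is smooth in $\mu$ up to $\mu=0$, then*
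$$B(z)u=k^{-1/2}\tilde u|_{\tau=1/16}.\tag{4.11}$$

*Proof.* We have $[\mathcal P,\chi]\tilde u=2J(\vartheta\chi)\vartheta\tilde u+\{\vartheta(J\vartheta\chi)\}\tilde u$. This is supported in $\frac12\le\tau\le\frac34$ and involves no tangential derivatives. There $|\partial_\tau^j\tau^{-z/2-1}|\le(CAk)^j|\tau^{-z/2-1}|$ for $j\le k$. Leibniz's rule, (4.3) and Lemma 4.2 therefore give
$$\|F\|\le(CAk)^{k+3}\|\tilde u\|_{\mathcal S}.$$
Apply Lemma 4.1, then the bound $2/(\delta k)$ to $k-1$ of the factors $\mathcal I$, and finally the Cauchy–Schwarz inequality to the last factor at $\tau=\frac1{16}$. The same steps apply to the tangential gradient. The result is the bound $(CA)^{k+4}k^4$, which implies (4.10).

In the second case, $V=\mathcal D(\chi\tilde u)$ is $\tau^{\beta/2}$ times a smooth function that vanishes near $\tau=1$. As $\Re\beta>0$, it belongs to $\mathcal V$, and it satisfies $\mathcal LV=F$. So $V=\mathcal L^{-1}F$, and (4.11) follows from (4.6). ∎

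## 5. Upper bounds for the counting function

For $0\le l\le k$ let
$$\tau_l=\tfrac1{16}4^{l/k},\qquad\Omega_l=X\setminus\{\tau\le\tau_l\},\qquad\gamma_lu=k^{-1/2}\tilde u|_{\tau=\tau_l}.$$
Consecutive boundaries $\partial\Omega_l$ are at distance $(\ln2)/k$, and $\mathcal S\subset\Omega_k$. Let $\mathcal X$ be $H^1(\Sigma)$ with the norm $|\cdot|_1$. For $\phi\in\mathcal X$, let $\Pi_l(z)\phi$ be the solution of $(\Delta+\zeta)u=0$ in $\Omega_l$ with $\gamma_lu=\phi$. Put
$$\Xi(z)=1+\frac{k^2}{\operatorname{dist}(\zeta,[0,\infty))},\qquad D=k^d\mu_1^{-d/2}.$$

To bound $\Pi_l$, extend $k^{1/2}y^{d/2}\phi$ into $\Omega_l$ by a cutoff in a layer of thickness $1/k$. The extension $u_1$ satisfies $\|u_1\|_{L^2}+k^{-1}\|du_1\|_{L^2}\le C|\phi|_1$. If $\Delta_D$ is the Dirichlet Laplacian of $\Omega_l$, then
$$\Pi_l\phi=u_1-(\Delta_D+\zeta)^{-1}(\Delta+\zeta)u_1,\qquad\|(k^2-\Delta_D)^{-1/2}(\Delta+\zeta)u_1\|_{L^2}\le CA^2k|\phi|_1.$$
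For $\lambda\ge0$ we have $(k^2+\lambda)^{1/2}/|\lambda-\zeta|\le CA^2\Xi/k$. The spectral theorem then gives
$$\|\Pi_l(z)\phi\|_{L^2(\Omega_l)}\le CA^4\,\Xi(z)\,|\phi|_1.\tag{5.1}$$

Now define
$$K(z)=B(z)\Pi_0(z):\mathcal X\to\mathcal X,\qquad\mathfrak d(z)=\det(I-K(z)).$$
The operator $\Pi_0$ is smoothing into $\mathcal S$, while $B$ is holomorphic and involves finitely many derivatives. So $K$ is a meromorphic family of trace class operators near $\mathbb D$. Its poles can occur only where $\zeta$ is a Dirichlet eigenvalue of $\Omega_0$.

**Lemma 5.1.** *The number $A$ can be fixed, independently of $k$, so that $\|K(z_0)\|\le\frac12$. With this choice, the singular values of $K$ satisfy*
$$\sum_j\ln\{1+2s_j(K(z))\}\le CkD\,\Xi(z)^{1/2}\qquad(z\in\mathbb D,\ \zeta\notin[0,\infty)).\tag{5.2}$$

*Proof.* Let $u=\Pi_0(z_0)\phi$, let $\varrho$ be the distance to $\partial\Omega_0$, and put
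$$w=\min\{1,(8\varrho-1)_+\}\exp\left\{\tfrac12z_0(\varrho-\tfrac14)_+\right\}.$$
At $z_0$ we have $-\zeta\ge\frac12z_0^2$. The identity
$$\int|d(wu)|^2-\zeta\int w^2|u|^2=\int|dw|^2|u|^2$$
gives $\frac14z_0^2\int w^2|u|^2\le64\int|u|^2$. Also $w\ge e^{z_0/5}$ on $\Omega_k$. Hence, by (4.10) and (5.1),
$$\|K(z_0)\|\le(CA)^{2k}\,CA^4e^{-Ak/5}.$$
This is at most $\frac12$ for all $k\ge4$ once $A$ is large. We fix such an $A$ and allow constants to depend on it.

Next let $T_l=\gamma_l\Pi_{l-1}$. By uniqueness for the Dirichlet problem,
$$K=B\,\Pi_k\,T_kT_{k-1}\cdots T_1.\tag{5.3}$$
The manifold $X$ has bounded geometry, and $|\zeta|\le Ck^2$. Apply interior elliptic estimates on balls of radius comparable with $1/k$ centred on $\partial\Omega_l$, and sum their squares. This gives
$$|\gamma_lu|_{4d+1}\le C\|u\|_{L^2(\Omega_{l-1})}$$
for every solution $u$ in $\Omega_{l-1}$. Only a fixed number of derivatives of $g$ enters this estimate.

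By Weyl's law on $\Sigma$, the inclusion from the norm $|\cdot|_{4d+1}$ to $|\cdot|_1$ has singular values
$$\left(1+\mu_1k^{-2}\lambda_j(-\Delta_0)\right)^{-2d}\le C(D/j)^4.$$
Therefore $s_j(T_l)\le C\,\Xi\,(D/j)^4$. Also $\|B\Pi_k\|\le C^k\,\Xi$, by (4.10) and (5.1).

Horn's inequality states that $\prod_{i\le j}s_i(TT')\le\prod_{i\le j}s_i(T)s_i(T')$. Applied to (5.3), it gives for every $j$
$$\prod_{i\le j}2s_i(K)\le\prod_{i\le j}(D_z/i)^{4k},\qquad D_z=CD\,\Xi^{1/2}.$$
The function $v\mapsto\ln(1+e^v)$ is convex and increasing. By Weyl's majorisation lemma (see [9, Chap. II] for both inequalities), the sum in (5.2) is at most
$$\int_0^\infty\ln\left\{1+(D_z/v)^{4k}\right\}dv=\frac{\pi D_z}{\sin(\pi/4k)}\le CkD_z.\qquad∎$$

This leads to the general upper bound.

**Theorem 5.2.** *Let $(X,g)$ be a smooth even asymptotically hyperbolic manifold of dimension $n=d+1$, and let $\mathcal M$ be given by (1.3). For each $a>1$ there is $C$ such that, for all $r\ge1$,*
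$$N(r)\le Cr^n\mathcal M(ar)^{d/2}.$$

*Proof.* Each Dirichlet eigenvalue of $\Omega_0$ is strictly monotone in $\mu_1$. By excluding countably many of the admissible values of $\mu_1$, we may assume that no resonance corresponds to such an eigenvalue.

We first show that resonances are zeros of $\mathfrak d$. Let $v$ be supported in a small ball outside the collar, and let $u=R(z)v$. In $\Omega_0$ we have $u=\Pi_0\gamma_0u+R_Dv$, where $R_D=(-\Delta_D-\zeta)^{-1}$. By (1.2) and (4.11), $\gamma_0u=Bu$. Since $I-K(z_0)$ is invertible, we obtain the meromorphic identity
$$R(z)v|_{\Omega_0}=\Pi_0(I-K)^{-1}BR_Dv+R_Dv.\tag{5.4}$$
At a resonance $z_*\ne0$, all factors other than $(I-K)^{-1}$ are holomorphic.

By the Gohberg–Sigal factorisation [6, App. C], $(I-K)^{-1}$ equals, up to invertible holomorphic factors, a holomorphic term plus $\sum_i(z-z_*)^{-m_i}\pi_i$. Here each $\pi_i$ has rank one, and $\sum m_i$ is the order of $z_*$ as a zero of $\mathfrak d$. The $i$th term contributes rank at most $m_i$ to the residue. By the last paragraph of section 1, the multiplicity of $z_*$ is therefore at most its order as a zero of $\mathfrak d$.

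We next count the poles. The polar part of $\Pi_0$ is simple in $\zeta$, and its rank is at most the multiplicity of the eigenvalue. So the number of poles of $\mathfrak d$ in $\mathbb D$ is at most twice the number of Dirichlet eigenvalues of $\Omega_0$ below $Ck^2$. By bounded geometry, the heat kernel of $X$ at time $k^{-2}$ is $O(k^n)$ on the diagonal, and it dominates the Dirichlet heat kernel. The number of poles is thus at most
$$Ck^n\operatorname{vol}(\Omega_0)\le CkD.$$
They all satisfy $\Re z\le\frac12d$, and so lie at distance at least $\frac12z_0$ from $z_0$.

Finally we estimate $\mathfrak d$ at the centre and on the boundary of $\mathbb D$. By Lemma 5.1,
$$-\ln|\mathfrak d(z_0)|=\ln\left|\det\{I+K(I-K)^{-1}\}(z_0)\right|\le CkD.$$
On $\partial\mathbb D$ we have $\ln|\mathfrak d|\le CkD\,\Xi^{1/2}$ and $\Xi\le1+1/|\Im\{(z/k)^2\}|$. The circle $k^{-1}\partial\mathbb D$ does not depend on $k$, and the imaginary part of the square has only simple zeros on it. So the mean of $\ln|\mathfrak d|$ over $\partial\mathbb D$ is at most $CkD$.

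Jensen's formula now bounds by $CkD$ the number of zeros in $|z-z_0|\le z_0+(1-2\delta)k$. This disc contains the disc $|z|\le(1-2\delta)k$. Hence
$$N((1-2\delta)k)\le CkD\le Ck^n\mathcal M(k+1)^{d/2}.$$
Choose $\delta$ with $(1-2\delta)a>1$ and take $k=\lceil r/(1-2\delta)\rceil$. For large $r$ we have $k+1\le ar$, and bounded $r$ is covered by enlarging $C$. ∎

## 6. Growth rates for Gevrey and related metrics

For a natural class of metrics $g_\psi$, Theorems 3.1 and 5.2 match. Suppose that $\psi$ satisfies (2.1), that $\Psi(x)\le C\psi(x)$ for large $x$, and that $\psi$ is holomorphic in a half-strip $\Re x>x_0$, $|\Im x|<\eta$, with
$$|\psi(x)|\le C\psi(\Re x-1).\tag{6.1}$$
Then $\tilde x-x=O(\psi(\Re x-1))$, so $x\mapsto\tilde x$ has a holomorphic inverse on a smaller half-strip. There, by (2.2), $\alpha=O(\psi(\Re\tilde x-2))$.

This half-strip is a sector in the variable $\mu=4e^{-2\tilde x}$. Take $\mu_*$ small and apply Cauchy's inequality on circles about $\mu$ whose radius is a small fixed multiple of $\mu$. For $j\ge1$ this gives
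$$\frac{|\alpha^{(j)}(\mu)|}{j!}\le C^je^{2j\tilde x}\psi(\tilde x-3)\le(Ce^6)^j\,\mathfrak m(j)^{2j}.$$
Thus $\mathcal M(r)\le C\mathfrak m(r)^2$. For each $a>1$ and all large $r$, we conclude that
$$c\,r^n\mathfrak m(r/a)^d\le N(r)\le C\,r^n\mathfrak m(ar)^d.\tag{6.2}$$
The consequences are collected below.

**Theorem 6.1.** *Let $n=d+1\ge2$.*

(i) *If a metric (1.1) satisfies $|\partial_\mu^jh|\le C^jj!^{\,\gamma}$ for all $j\ge1$, where $\gamma\ge1$, then*
$$N(r)=O\big(r^{n+d(\gamma-1)/2}\big).$$

(ii) *For $p>0$ and $\psi=\exp(-\cosh^px)$, the metric $g_\psi$ satisfies the hypothesis of* (i) *with $\gamma=1+2/p$, and*
$$\liminf_{r\to\infty}\frac{N(r)}{r^{n+d/p}}\ge\frac{2\kappa_p^d}{d!\,(n+d/p)},\qquad\kappa_p=\max_{0<t<t_0}t\{-2\rho(t)\}^{1/p}.$$
*Hence the exponent in* (i) *is optimal for every $\gamma>1$, and every order of growth greater than $n$ occurs.*

(iii) *For $\psi=e^{-x^2}$ we have $\ln N(r)\sim\frac12dr$.*

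(iv) *For every nondecreasing function $\Phi$ there is a $\psi$ satisfying (2.1) such that $N(r)\ge\Phi(r)$ for all large $r$. The same holds for $\epsilon\psi$, for every $\epsilon\in(0,1]$.*

*Proof.* In (i) we have $\mathcal M(r)\le Cr^{\gamma-1}$, and Theorem 5.2 applies.

In (ii), condition (6.1) holds for $\eta$ so small that $p\eta<\frac12\pi$ and $\cos(p\eta)>e^{-p}$. Also $\mathfrak m(\nu)\asymp\nu^{1/p}$. So $\mathcal M(r)\le Cr^{2/p}$, which gives the stated Gevrey index.

Now let $t_*$ attain the maximum defining $\kappa_p$, fix $\kappa\in(0,\kappa_p)$, and define $x_\nu$ by $\sinh x_\nu=\kappa\nu^{1/p}/t_*$. Suppose that $\nu+1\le\Lambda\le\kappa\nu^{1+1/p}$. On $[x_\nu,x_\nu+1/\nu]$ we have
$$t\le t_*,\qquad\Psi=o(1),\qquad\ln\psi=-\nu(\kappa/t_*)^p\{1+o(1)\}.$$
For large $\nu=2j-\frac12$, (3.7) therefore gives
$$\Theta\ge\nu\left\{(\kappa_p^p-\kappa^p)t_*^{-p}+o(1)\right\}>0.$$
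The corresponding harmonics span a space of dimension asymptotic to $2(\kappa\nu^{1+1/p})^d/d!$. Apply (3.6), sum over $j$, and let $\kappa\to\kappa_p$.

In (iii), (6.1) holds and $\mathfrak m(\nu)=e^{\nu/2}$. The assertion follows from (6.2) on letting $a\to1$.

For (iv), take an increasing sequence $x_j\ge j$ with $e^{x_j/2}\ge\Phi(2j+2)$. Let $\omega$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
$$\psi(x)=\sum_{j\ge1}e^{-jx_j}\,\omega(|x|-x_j).$$
This satisfies (2.1), because $\sum_je^{(N-j)x_j}$ converges for every $N$. Evaluating (3.8) at $x_j$ gives $\mathfrak m(j)\ge e^{x_j/2}$, and Theorem 3.1 with $a=2$ proves the claim. Replacing $\psi$ by $\epsilon\psi$ multiplies $\mathfrak m(\nu)$ by $\epsilon^{1/(2\nu)}$, which tends to $1$. ∎

For small $\epsilon$ the metrics in (iv) are negatively curved metrics on $\mathbb R^n$, so they have no trapped geodesics. By (2.2) they also agree with the hyperbolic metric to infinite order at the boundary. Thus neither the absence of trapping nor the boundary Taylor series of the metric places any restriction on the growth of $N(r)$.
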